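\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cZ{\mathcal Z}
\def\cP{\mathcal P}
\def\one{\mathbf 1}
\def\Om{\Omega}
\def\eps{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Fuglede's conjecture holds for all planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fuglede's conjecture arose from a question about connected open sets, and it has recently been disproved for disconnected subsets of the plane. We prove that a connected open set $\Om\subset\R^2$ of finite measure is spectral if and only if it tiles by translations, and that it then tiles by a lattice. Nothing is assumed about the boundary of $\Om$, and $\Om$ may be unbounded. This solves Segal's problem on commuting partial derivatives for planar domains of finite measure and proves the periodic tiling conjecture for them. It also shows that every planar self-affine tile with connected interior is spectral. The proof combines a strengthening of the weak tiling condition with an analysis of the angles under which the translates of a connected set see one another.
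\end{abstract}

\maketitle

\section{Introduction}

Put $e(x)=e^{2\pi ix}$. A Borel probability measure $\mu$ on $\R^d$ is {\it spectral}, with {\it spectrum} $\Lambda$, when the functions $e(\lambda\cdot x)$, $\lambda\in\Lambda$, are an orthonormal basis of $L^2(\mu)$. A set of finite positive measure is {\it spectral} when its normalized Lebesgue measure is. By a {\it domain} we mean a non-empty connected open set.

\medskip

Segal asked on which domains $\Om$ the operators $-i\partial/\partial x_j$, defined on $C_c^\infty(\Om)$, have commuting self-adjoint extensions. For domains of finite measure this happens exactly when $\Om$ is spectral. This was shown by Fuglede \cite{F} under a regularity assumption, which Pedersen \cite{P} removed. Fuglede proved that lattice tiles are spectral, and he conjectured that the spectral sets are precisely the translational tiles. Tao \cite{T} found the first counterexample, in dimension five, and Zhang \cite{Z} has now shown that both implications fail in the plane. In the positive direction, the conjecture holds for convex bodies, by Iosevich, Katz and Tao \cite{IKT} in the plane and by Lev and Matolcsi \cite{LM} in all dimensions.

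\medskip

Self-similar measures provide a second source of positive results \cite{JP,LaW}. Fu, He and Lau \cite{FHL} asked whether product-form self-similar tiles on the line are spectral. An and Lai \cite{AL} proved this for all tiles with base $p^\alpha q$, by means of product-form Hadamard triples. They start from the expectation that spectrality forces a strong geometric property on the support of a measure. The present paper determines this property for all connected open sets in the plane.

\subsection{Connected sets in the plane}
Greenfeld and Kolountzakis \cite{GK} turned counterexamples to Fuglede's conjecture into connected ones at a cost in dimension, and they asked for the least dimension of a connected counterexample. Their construction, applied to Zhang's example, gives a spectral domain in $\R^4$ that does not tile.

In the plane, the closest published results are the following. A closed topological disk that tiles by translations also tiles by a lattice, by Beauquier and Nivat \cite{BN} and Kenyon \cite{Ke}. A convex spectral domain tiles \cite{IKT}. For non-convex polygons, several necessary conditions for spectrality are known \cite{KP,KLM}. A general domain, however, can behave very differently from a disk.

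\begin{example}\label{ex}
For each continuous $f:(0,1)\to\R$, the domain
$$\Om_f=\{(x,y):0<y<1,\ f(y)<x<f(y)+1\}$$
tiles by $\Z^2$. If $f(y)=2\sin(1/y)$, its closure is not locally connected. The closures of $\Om_f$ and $\Om_f+(5,0)$ then meet, although four other tiles lie between them. If $f(y)=1/y$, the tile is unbounded. In neither case is there a boundary curve that could be cut into arcs and matched in pairs.
\end{example}

\subsection{Overview of the paper}
We prove Fuglede's conjecture for every planar domain of finite measure (Theorem \ref{main}). The theorem and its proof give the following.
\begin{enumerate}
\item Segal's question has a geometric answer for planar domains of finite measure (Corollary \ref{segal}).
\item Every such domain that tiles by translations tiles by a lattice. This extends the theorem of \cite{BN,Ke} on disks.
\item Planar self-affine tiles with connected interior are spectral, with no arithmetic condition on the matrix or the digits (Corollary \ref{affine}).
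\item In every dimension, bounded open spectral sets satisfy two conditions that go beyond the weak tiling of \cite{LM} (Theorem \ref{necessary}).
\end{enumerate}

\section{Setup and Main Results}

We say that $\Om$ {\it tiles} by $T$ if $\one_\Om*\delta_T=1$ almost everywhere, where $\delta_T=\sum_{t\in T}\delta_t$.

\begin{theorem}\label{main}
For a domain $\Om\subset\R^2$ of finite measure, the following are equivalent.
\begin{enumerate}
\item $\Om$ is spectral.
\item $\Om$ tiles by translations.
\item $\Om$ tiles by a lattice.
\item For some $m\ge0$ and some Borel probability measure $\sigma$ on $\R^m$, the product of normalized Lebesgue measure on $\Om$ with $\sigma$ is spectral.
\end{enumerate}
\end{theorem}

\subsection{Tiling systems}
For an open set $\Om$ we write
$$K=\overline\Om,\qquad \Om_a=\Om+a,\qquad K_a=K+a,\qquad \Delta=\Om-\Om .$$

\begin{Def}\label{system}
Let $\Om\subset\R^d$ be bounded and open. Let $S=-S$ be a closed set with $S\cap\Delta=\{0\}$, and call $Q$ a {\it clique} if $(Q-Q)\cap S\subset\{0\}$. Let $\nu$ be a positive locally finite measure supported in $S$. The pair $(S,\nu)$ is a {\it tiling system} for $\Om$ if
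\begin{itemize}
\item[(A)] $\one_\Om*\nu=1$ almost everywhere;
\item[(B)] $\nu(Q)\le1$ for every Borel clique $Q$;
\item[(C)] for all $t\in S$ and $x\in\R^d$ there is $u\in S\cap(S+t)$ with $x\in K_u$.
\end{itemize}
\end{Def}

Condition (A) is the weak tiling of Lev and Matolcsi. Condition (B) bounds the total weight of translates that exclude one another, whether or not they have a common point. Condition (C) extends any admissible pair of translates by a third one that covers a prescribed point.

\begin{theorem}\label{necessary}
Let $\Om\subset\R^d$ be an open set of finite positive measure satisfying condition {\rm(ii)} or {\rm(iv)} of Theorem \ref{main}. Then
\begin{equation}\label{iso}
|Q|\le|\Om|\quad\text{for every measurable $Q$ with }Q-Q\subset\Delta .
\end{equation}
If $\Om$ is bounded, then it has a tiling system.
\end{theorem}

\subsection{Two geometric theorems}
The planar part of the argument makes no reference to spectra.

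\begin{theorem}\label{unbounded}
An unbounded planar domain of finite measure that satisfies \eqref{iso} tiles by a lattice.
\end{theorem}

\begin{theorem}\label{bounded}
A bounded planar domain that has a tiling system tiles by a lattice.
\end{theorem}

The round disk satisfies \eqref{iso}, so Theorem \ref{unbounded} is false for bounded domains.

\medskip

Section 3 collects the plane topology that we need and outlines the argument. Theorem \ref{necessary} is proved in Section 4, Theorem \ref{unbounded} in Section 5, and Theorem \ref{bounded} in Sections 6 and 7. Section 8 contains the applications.

\section{Preliminaries}

Identify $\R^2$ with $\C$, and let $\Om$ be a domain, translated so that $0\in\Om$. Thus $a\in\Om_a$. Put
$$\cZ=\C\setminus\Delta,\qquad \kappa=\operatorname{dist}(0,\cZ)>0 .$$
We say that $a$ and $b$ {\it overlap} if $a-b\in\Delta$, and that they are {\it apart} if $a-b\in\cZ$. In the second case $\Om_a\cap K_b=\emptyset$. Closed and open segments are written $[a,b]$ and $(a,b)$. For $z\notin[a,b]$, let $\angle(a,b;z)\in(-\pi,\pi)$ be the argument of $(b-z)/(a-z)$. It is positive when $z$ lies to the left of the directed line from $a$ to $b$.

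\subsection{Angles}
We use the criterion of Borsuk and Eilenberg \cite{E}. For a compact set $C$ and $z\notin C$, it says that $\arg(\cdot-z)$ has a continuous branch on $C$ if and only if $z$ lies in the unbounded component of $\C\setminus C$.

A {\it chain} $\Gamma$ from $a$ to $b$ consists of points $a=a_0,\dots,a_n=b$ and continua $C_j$ containing $a_{j-1}$ and $a_j$. If $\arg(\cdot-z)$ has a continuous branch on each $C_j$, we let $\Gamma(z)$ be the sum of their increments from $a_{j-1}$ to $a_j$. Each increment is jointly continuous in $z$ and its two endpoints. For a path $\gamma$, we likewise write $\gamma(z)$ for the variation of $\arg(\cdot-z)$ along $\gamma$.

The function $\Gamma(z)$ is a continuous branch of $\arg(z-b)-\arg(z-a)$. Hence, if it is defined along a path $\gamma$ from $c$ to $d$, then
\begin{equation}\label{swap}
\Gamma(d)-\Gamma(c)=\gamma(b)-\gamma(a).
\end{equation}

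Let $\Om$ be bounded. For $p\in K_a\cap K_b$, denote by $[a,p,b]$ the chain that runs through $K_a$ from $a$ to $p$ and through $K_b$ from $p$ to $b$. If $c$ is apart from $a$, then $\Om_c$ is connected, misses $K_a$ and is not contained in $\conv K_a$. So it lies in the unbounded component of $\C\setminus K_a$.

\begin{Lem}\label{angle}
Let $\Om$ be bounded, let $p\in K_a\cap K_b$, and let $c\notin[a,b]$ be apart from $a$ and $b$. Then $[a,p,b](c)=\angle(a,b;c)$.
\end{Lem}

\begin{proof}
For $q\in\Om$, let $\Gamma_q$ run through $K_a$ from $a+q$ to $p$ and through $K_b$ from $p$ to $b+q$. Then $\Gamma_q(c+q)$ is continuous in $q$ and congruent to $\angle(a,b;c)$ modulo $2\pi$. It is therefore constant on $\Om$. Choose a real linear functional $f$ with $f(c)>f(a),f(b)$, and choose $q$ with $f(q)$ close to $\max_Kf$. Then $K_a\cup K_b$ lies in the half-plane $\{f<f(c+q)\}$, so $|\Gamma_q(c+q)|<\pi$.
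\end{proof}

The collinear case is a variant of Hopf's theorem on chords \cite{H}. For bounded $\Om$, call a line through $0$ {\it special} if the boundary of $\conv K$ contains a parallel segment of length at least $\kappa$. There are finitely many special lines.

\begin{Lem}\label{hopf}
Let $\Om$ be bounded, let $c\in(a,b)$ be apart from $a$ and $b$, and put $\ell=\R(b-a)$.
\begin{enumerate}
\item There is $\eta_\ell>0$, depending only on $\Om$ and $\ell$, such that every path of diameter less than $\eta_\ell$ from $K_a$ to $\Om_b$ meets $\Om_c$.
\item $K_a\cap K_b\subset K_c$.
\item If $K_a\cap K_b\ne\emptyset$, then $\ell$ is special.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $a<c<b$ are real. Let $q^+$ and $q^-$ be the rightmost points of $K_c$ on its upper and lower horizontal supporting lines. Draw vertical rays outwards from these points. Since $c-a\ge\kappa$, the distance from the rays to $K_a$ has a lower bound $2\eta_\ell>0$ that depends only on $\Om$ and $\ell$.

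Join $q^\pm$ to $\Om_c$ by segments of length less than $\eps$, and join the two new endpoints inside $\Om_c$. Together with the rays, this gives a curve $\lambda_\eps$ from $-i\infty$ to $i\infty$ in the vertical strip spanned by $K_c$. Every continuum with points on both sides of the strip meets $\lambda_\eps$. The set $K_a$ has a point to the left of the strip, and it misses $\lambda_\eps$ for small $\eps$.

Given a path $\beta$ as in (i), continue it by a path $\beta'$ in $\Om_b$ to a point on the right of the strip. The path $\beta'$ stays a positive distance inside the two supporting lines, so it misses $\lambda_\eps$ for small $\eps$. Thus $\beta$ meets $\lambda_\eps$, and it can do so only in $\Om_c$. This proves (i). For (ii), apply (i) to short segments from a point of $K_a\cap K_b$ to $\Om_b$. If $\ell$ is not special, then $q^\pm\notin K_b$. So $K_a\cup K_b$ misses $\lambda_\eps$ for small $\eps$, and it cannot be connected.
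\end{proof}

\begin{Lem}\label{cross}
Let $\Om$ be any planar domain.
\begin{enumerate}
\item If $c\in(a,b)$ is apart from $a$ and $b$, then $a$ and $b$ are apart.
\item Suppose that $a,b$ overlap, that $c,d$ overlap, and that each of $a,b$ is apart from each of $c,d$. Then $[a,b]\cap[c,d]=\emptyset$.
\item If $t,u\in\cZ$ are linearly independent and overlap, then $jt+ku\in\cZ$ for all integers $j,k\ge0$ that are not both zero.
\end{enumerate}
\end{Lem}

\begin{proof}
Finitely many overlaps persist in a suitable bounded subdomain. So in (i) and (ii) we may take $\Om$ bounded. Part (i) follows from Lemma \ref{hopf}(ii), since $\Om_a\cap K_c=\emptyset$.

If the segments in (ii) meet, then by (i) they cross transversally at interior points. Say $d$ lies to the left of the line from $a$ to $b$. Join $a$ to $b$ in $\Om_a\cup\Om_b$, and $c$ to $d$ in $\Om_c\cup\Om_d$. These paths are disjoint, so \eqref{swap} and Lemma \ref{angle} give
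$$\angle(a,b;d)-\angle(a,b;c)=\angle(c,d;b)-\angle(c,d;a).$$
The left side is positive and the right side is negative, a contradiction.

For (iii), use induction on $j+k$. The case $jk=0$ follows from (i). Otherwise put $z=jt+ku$. The segments $[0,z]$ and $[t,u]$ meet, and $t,u,z-t,z-u\in\cZ$. By (ii), $z\in\cZ$.
\end{proof}

\subsection{Strategy of the proof of Theorem \ref{main}}
We first deduce the main theorem from the other three.

\medskip

\noindent{\it Proof of Theorem \ref{main} assuming Theorems \ref{necessary}--\ref{bounded}.}
If $\Om$ tiles by a lattice, then the dual lattice is a spectrum \cite{F}. So (iii) implies (i) and (ii), and (i) is the case $m=0$ of (iv). Each of (ii) and (iv) implies (iii), by Theorem \ref{necessary} followed by Theorem \ref{unbounded} or Theorem \ref{bounded}.\qquad$\Box$

\medskip

The remaining work has three parts.
\begin{enumerate}
\item A spectrum attaches an orthogonal projection to each small set. The set $S$ records which pairs of projections are not orthogonal.
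\item If $\Om$ is unbounded, overlapping translates cannot surround it. This forces one half of $\cZ$ to be a semigroup, and a long chain in the associated order is almost a tiling.
\item If $\Om$ is bounded, we look for three vectors such that the corresponding translates of $K$ have a common point, and so do those of $-K$. Such vectors lead to a tiling lattice. We find them by applying (B) to two cliques, which mix translates of $\Om$ covering one point with translates of $-\Om$ covering another.
\end{enumerate}

\section{Proof of Theorem \ref{necessary}}

\subsection{Tiles}
Let $\Om$ tile by $T$, with $0\in T$. Then $(T-T)\cap\Delta=\{0\}$. If $Q-Q\subset\Delta$, the sets $Q-t$ with $t\in T$ are disjoint, so $|Q|=\sum_t|(Q-t)\cap\Om|\le|\Om|$.

For bounded $\Om$, take $S=\overline{T-T}$ and $\nu=\delta_T$. Conditions (A) and (B) are clear. The set $K+T$ is closed and dense, so it is the whole space. Given $x$ and $t=a-b$ with $a,b\in T$, choose $c\in T$ with $x+b\in K_c$. Then $u=c-b$ satisfies (C). A limit gives (C) for all $t\in S$.

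\subsection{Spectral sets}
Assume (iv). After a linear change of variables, the product of normalized Lebesgue measure on $-\Om$ with $\sigma$ has a spectrum $\Lambda$. For $c\in\ell^2(\Lambda)$ put
$$F_c(y,y')=|\Om|^{-1/2}\sum_{\lambda\in\Lambda}c_\lambda\, e(\lambda\cdot(y,y')).$$
For every $x$, the map $c\mapsto F_c$ is unitary onto $L^2((x-\Om)\times\R^m,dy\,d\sigma)$. For a Borel set $E$ covered by finitely many translates of $-\Om$, define a bounded positive operator $P(E)$ on $\ell^2(\Lambda)$ by
$$\langle P(E)c,c\rangle=\int_E\int|F_c(y,y')|^2\,d\sigma(y')\,dy .$$
Then $P$ is additive and $P(x-\Om)=I$. If $E\subset x-\Om$, the above unitary map turns $P(E)$ into multiplication by $\one_E$. So subsets of one translate of $-\Om$ give orthogonal projections, and disjoint subsets give mutually orthogonal ones. Fix $r_0>0$ such that every set of diameter less than $r_0$ lies in such a translate. Also, $P(E+s)=U_s^*P(E)U_s$, where $(U_sc)_\lambda=e(\lambda\cdot(s,0))c_\lambda$. The operators $U_s$ are the local translations of \cite{F}.

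Let $B_r$ be the open ball of radius $r$ about $0$, and define
$$S=\{t:\ P(B_r)P(B_r+t)\ne0\ \text{ for all }0<r<r_0/2\}.$$
If two projections are orthogonal, so are any subprojections of them. Hence $S$ is closed. It is symmetric and contains $0$. If $0\ne t\in\Delta$, then $0$ and $t$ lie in one open set $x-\Om$, so $t\notin S$. By covariance, compactness and additivity, bounded Borel sets $E,E'$ satisfy
\begin{equation}\label{orth}
P(E)P(E')=0\quad\text{whenever}\quad(\overline E-\overline{E'})\cap S=\emptyset .
\end{equation}

Let $Q$ be a compact clique. As $S\setminus\{0\}$ is closed, $Q$ has a bounded open neighborhood $U$ whose closure is a clique. Cut $U$ into finitely many Borel sets of diameter less than $r_0/2$. Two different pieces have orthogonal projections. Indeed, either their closures meet, and they lie in one translate of $-\Om$, or \eqref{orth} applies. Therefore
\begin{equation}\label{bessel}
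P(U)\le I .
\end{equation}
This is the mechanism of Lov\'asz's orthonormal representations of graphs \cite{Lo}. Testing \eqref{bessel} on a coordinate vector gives $|Q|\le|U|\le|\Om|$. Since every $Q$ with $Q-Q\subset\Delta$ is a clique, \eqref{iso} follows by inner regularity. The use of this inequality for spectral sets goes back to Kolountzakis \cite{Ko}.

Now let $\Om$ be bounded. Choose unit vectors $c_r$ in the range of $P(B_r)$, and put $\nu_r(E)=\langle P(E)c_r,c_r\rangle$. We have $\nu_r(x-\Om)=1$ for all $x$. So the $\nu_r$ have a vague limit $\nu$ along some sequence $r\to0$, and $\nu$ satisfies (A). It is supported in $S$ by \eqref{orth}, and it satisfies (B) by \eqref{bessel}.

Suppose that (C) fails for some $t$ and $x$. Then the compact set $x-K$ misses $S\cap(S+t)$. Cut $x-\Om$ into finitely many Borel sets $E_j$ such that each $\overline{E_j}$ misses $S$ or $S+t$. For small $r$, \eqref{orth} gives
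$$P(B_r)P(B_r+t)=\sum_jP(B_r)P(E_j)P(B_r+t)=0 .$$
This contradicts $t\in S$.\qquad$\Box$

\section{Unbounded domains}

In this section $\Om$ is an unbounded planar domain containing $0$.

\subsection{A semigroup of translations}
An {\it edge} is a segment $[t,u]$ whose endpoints lie in $\cZ$ and overlap. By Lemma \ref{cross}(i), no edge contains $0$. The negative of an edge is an edge. For a finite set $F\subset\Delta$, an {\it $F$-edge} is an edge with $u-t\in F\cup(-F)$. If $[t,u]$ is an $F$-edge with independent endpoints, then Lemma \ref{cross}(iii) shows that each multiple $[kt,ku]$, $k\ge1$, is a union of $F$-edges.

\begin{Lem}\label{barrier}
For each finite $F\subset\Delta$ there are $\eps,R>0$ with the following property. No closed curve in $\{|z|>R\}$ that stays within $\eps$ of the union of the $F$-edges winds around $0$.
\end{Lem}

\begin{proof}
By Lemma \ref{cross}(ii) and compactness, we can choose $\eps$ so that, whenever two $F$-edges are within $3\eps$ of each other, an endpoint of one overlaps an endpoint of the other. Given a curve as in the statement, cut it into arcs of diameter less than $\eps$, and choose an $F$-edge near each division point. We obtain a closed polygon with vertices $t_j\in\cZ$ in which consecutive vertices overlap. It follows the curve at a distance bounded in terms of $F$. For large $R$, it therefore has the same winding number about $0$.

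Replace each side $[t_j,t_{j+1}]$ by a path that runs through $\Om_{t_j}$ and then through $\Om_{t_{j+1}}$. By Lemma \ref{angle}, applied to a bounded subdomain, the winding number does not change. The new closed curve misses $\Om$, which is connected, is unbounded and contains $0$. So the winding number is zero.
\end{proof}

We call a closed curve excluded by this lemma a {\it barrier}.

\begin{Prop}\label{semigroup}
After an orthogonal change of coordinates, the set
$$\cP=\{z\in\cZ:\ \im z>0\ \text{ or }\ z\in(0,\infty)\}$$
is closed under addition.
\end{Prop}

\begin{proof}
Say that a line through $0$ is {\it crossed} if some edge has its endpoints strictly on opposite sides of it.

\medskip

\noindent{\bf Step 1: Some line is not crossed.}
Suppose otherwise. By symmetry, the open cones spanned by edges with independent endpoints cover $\C\setminus\{0\}$. Divide the plane into finitely many closed sectors, in cyclic order, so that the $j$-th sector lies, apart from $0$, in the open cone spanned by an edge $E_j$. Let $F$ consist of the vectors of these edges, and let $d_j$ be the distance from $0$ to the line of $E_j$. By Dirichlet's theorem there are arbitrarily large integers $k_j$ for which the numbers $k_jd_j$ are as close to one another as we wish.

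Follow $k_jE_j$ across the $j$-th sector. On the next boundary ray we must pass to $k_{j+1}E_{j+1}$. If the two edges are parallel, the gap can be made smaller than $\eps$. If they are not parallel, their multiples form a grid of parallelograms near the far part of that ray, and we travel along this grid. The result is a barrier, which is impossible.

\medskip

\noindent{\bf Step 2: A dichotomy.}
Let $\ell$ be a line that is not crossed, and take it as the real axis. If $t,u\in\cZ$ and $t+u\in\Delta$, then $[-t,u]$ is an edge. Hence $\cZ^+=\cZ\cap\{\im z>0\}$ is closed under addition, and so is $\cZ\cap(0,\infty)$. If no edge joins the negative half-axis to $\cZ^+$, the same remark shows that $\cP$ is closed under addition. After a reflection, the same holds if no edge joins the positive half-axis to $\cZ^+$.

In the remaining case there are edges $[s,t]$ and $[-s',t']$ with $s,s'>0$ and $t,t'\in\cZ^+$. Put $w=t-s$ and $w'=t'+s'$. We claim that then
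\begin{itemize}
\item[$(*)$] for each $\eps>0$ there are arbitrarily large $z\in\ell$ such that both lines $\pm z+\R w$ lie within $\eps$ of the union of the $\{w,w'\}$-edges.
\end{itemize}

The closure $G$ of $\{js-j's':j,j'\in\Z_{\ge0}\}$ is a group containing $s$ and $s'$. By Lemma \ref{cross}(iii), and because $\cZ$ is closed and $\cZ^+$ is a semigroup, we have $nt+n't'+G\subset\cZ$ for all integers $n,n'\ge1$. Choose large integers $k,k'$ with $|ks-k's'|<\eps$. Then $\cZ$ contains the points
$$ks,\qquad ks+w,\qquad ks+nw+n'w'\quad(n,n'\ge1),$$
and also the points
$$-k's',\qquad -k's'+w',\qquad -k's'+nw+n'w'\quad(n,n'\ge1).$$
Each family is connected by $\{w,w'\}$-edges in the closed upper half-plane, far from $0$.

If $w$ and $w'$ were not parallel, the two grids of edges would meet. This would give a path from $ks$ to $-k's'$, which together with its negative would form a barrier. So $w$ and $w'$ are parallel, and the half-lines $ks+\R_+w$ and $-k's'+\R_+w$ are unions of edges. They and their negatives prove $(*)$.

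\medskip

\noindent{\bf Step 3: Conclusion.}
Suppose that the proposition is false. Then every uncrossed line has property $(*)$ for some direction $w$ transversal to it. Take an uncrossed line $\ell$ and the corresponding $w$. If $\R w$ is crossed by an edge, then large multiples of this edge and of its negative cross both lines $\pm z+\R w$. If $\R w$ is not crossed, then $(*)$ for $\R w$ provides two distant lines in another direction. In either case, with a finite set $F$ fixed in advance, we obtain a parallelogram that is a barrier.
\end{proof}

\subsection{Proof of Theorem \ref{unbounded}}
Take $\cP$ as in Proposition \ref{semigroup}, so that $\cZ=\cP\cup(-\cP)$.

We first construct a tiling, by the argument of Mirsky's theorem \cite{M}. The relation $x'-x\in\cP$ is a strict partial order on $[0,R]^2$. Let $h(x)$ be the largest cardinality of a totally ordered subset with greatest element $x$. The function $h$ is bounded because $\kappa>0$, and it is Borel because $\cP$ is $\sigma$-compact. Each level set $Q$ of $h$ satisfies $Q-Q\subset\Delta$, so $\max h\ge R^2/|\Om|$ by \eqref{iso}. Thus there is a set $T_R\subset[0,R]^2$ of at least $R^2/|\Om|$ points that are pairwise apart.

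These points are $\kappa$-separated and $\one_\Om$ is integrable. Hence the non-negative function $1-\one_\Om*\delta_{T_R}$ has integral $o(R^2)$ over the square. By averaging, we can translate the sets $T_R$ so that this function tends to $0$ in $L^1_{\rm loc}$. A subsequence of the translates converges locally to a set $T$. By the uniform separation, $\Om$ tiles by $T$.

Put $W=\Om+\cP$. Since $\cP+\cP\subset\cP\subset\cZ$, the set $W$ misses $\Om$ and $\Om-\cP$. So for each $a\in T$, the translates of $\Om$ by $(T-a)\cap\cP$ tile $W$. For $a,b\in T$, the translation-bounded measure
$$\tau=\delta_{(T-a)\cap\cP}-\delta_{(T-b)\cap\cP}$$
therefore satisfies $\tau*\one_\Om=0$.

Choose $r>0$ so that $\widehat{\one_\Om}$ has no zero on $[-r,r]^2$. Let $\mathcal B$ be the space of Schwartz functions on $\R$ whose Fourier transform is supported in $[-r,r]$. By Wiener's lemma, $\tau$ annihilates $\varphi(x)\chi(y)$ for all $\varphi,\chi\in\mathcal B$. Now recall that a tempered distribution supported on a half-line is zero if its Fourier transform vanishes on an interval. We apply this to the projection of $\varphi(x)\,d\tau(x,y)$ to the $y$-axis. It follows that the restriction of $\tau$ to each horizontal line annihilates $\mathcal B$. The restriction to the real axis is supported on a half-line, so it is zero.

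The same argument works for $-\cP$. We conclude that neither the set $G_0=(T-a)\cap\R$ nor any of the sums
\begin{equation}\label{rows}
\sum_{x:\ x+iy\in T-a}\varphi(x)\qquad(y\in\R,\ \varphi\in\mathcal B)
\end{equation}
depends on $a\in T$. In particular, $G_0$ is a discrete group.

If $G_0=\{0\}$, each horizontal line contains at most one point of $T$. The sums \eqref{rows} then determine $T-a$. So $T-a$ is independent of $a$ and is a group. It is discrete and $\Om$ tiles by it, so it is a lattice.

If $G_0=s\Z$ with $s>0$, the non-empty rows of $T$ are cosets of $s\Z$. Taking $\varphi\ge0$ in \eqref{rows} shows that $\im(T-a)$ is independent of $a$, hence is a group. Since $T$ is separated and $\Om$ has finite measure, this group is $h\Z$ for some $h>0$. Integrating the tiling identity over $[0,s]\times[0,h]$ gives $|\Om|=sh$. Choose $u\in T-a$ with $\im u=h$. Then $u+s\Z\subset\cP$, so all non-zero points of the lattice $s\Z+u\Z$ lie in $\cZ$. This lattice packs $\Om$ and has covolume $|\Om|$, so it gives a tiling.\qquad$\Box$

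\section{Perfect triples}

In this section and the next, $\Om$ is a bounded planar domain with a tiling system $(S,\nu)$. The first two assertions of the following lemma are due to Lev and Matolcsi \cite{LM}.

\begin{Lem}\label{basic}
We have $|\partial\Om|=0$, and $\C\setminus K$ is connected. Moreover, $(S,\nu)$ is a tiling system for every translate of $\Om$ or of $-\Om$.
\end{Lem}

\begin{proof}
No $\Om_u$ with $u\in S$ meets $\partial\Om$ or a bounded component of $\C\setminus K$. By (A), these sets are null, and this gives the first two claims. By (B), the function $g=1-\one_{-\Om}*\nu$ is non-negative. By (A) we have $\one_\Om*g=0$, so $g=0$ almost everywhere. Condition (C) for $-\Om$ follows from $S=-S$.
\end{proof}

If $a$ and $b$ are apart, a {\it pocket} of $\{a,b\}$ is a bounded component of $\C\setminus(K_a\cup K_b)$.

\begin{Lem}\label{pocket}
Let $G$ be a pocket of $\{a,b\}$. If $c$ is apart from $a$ and $b$, and $K_c$ meets $G$, then $\Om_c\subset G$ and $c\in(a,b)$. If $a-b\in S$, then every point of $G$ lies in such a set $K_c$ with $c-a,\,c-b\in S$.
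\end{Lem}

\begin{proof}
The connected set $\Om_c$ meets $G$ and misses $\partial G$, so it lies in $G$. Then $K_c\subset\conv(K_a\cup K_b)$, and comparing support functions gives $c\in[a,b]$. The last assertion follows from (C).
\end{proof}

\begin{Def}
A pair $\{a,b\}$ is {\it good} if $a,b$ are apart and either $a-b\in S$ or the pair has no pocket. Three non-collinear points $a_0,a_1,a_2$ form a {\it perfect triple} if all three pairs are good and
$$\bigcap_j(a_j+K)\ne\emptyset,\qquad\bigcap_j(a_j-K)\ne\emptyset .$$
\end{Def}

Perfect triples take the place of the triads of mutually adjacent tiles used in \cite{BN}.

\begin{Prop}\label{perfect}
If there is a perfect triple, then $\Om$ tiles by a lattice.
\end{Prop}

We first show how to shorten one side of a triangle.

\begin{Lem}\label{replace}
Let $t,u$ be linearly independent and let $s\in(0,u)$. Suppose that the pairs $\{0,t\}$, $\{t,u\}$, $\{0,s\}$ and $\{s,u\}$ are good, and that
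$$K\cap K_t\cap K_u\ne\emptyset,\qquad K_t\cap K_s\subset K\cup K_u .$$
Then $t$ and $s$ are apart, and $\{t,s\}$ has no pocket.
\end{Lem}

\begin{proof}
The set $\Om_t$ misses $K\cup K_u$, so it misses $K_s$. Thus $t$ and $s$ are apart. Suppose that $z$ lies in a pocket of $\{t,s\}$. By Lemma \ref{pocket}, $z\notin K\cup K_u$.

Suppose that $z$ also lies in a pocket $G$ of one of the four given pairs $\{a,b\}$. Then $a-b\in S$, so $z\in K_c$ for some $c\in(a,b)$ with $\Om_c\subset G$. By Lemma \ref{pocket}, $K_t$ and $K_s$ miss $G$, so $c$ is apart from $t$ and $s$. The same lemma now gives $c\in(t,s)$. This is impossible, as $(a,b)\cap(t,s)=\emptyset$.

Take $p\in K\cap K_t\cap K_u$. By Lemma \ref{hopf}(ii), also $p\in K_s$. Choose branches of $\arg(\cdot-z)$ on $K,K_t,K_u,K_s$ that agree at $p$. For each of the four given pairs, $z$ is in no pocket, so the two branches agree wherever both are defined. Since $K_t\cap K_s\subset K\cup K_u$, the branches on $K_t$ and $K_s$ agree as well. We have obtained a continuous branch on $K_t\cup K_s$, which contradicts the choice of $z$.
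\end{proof}

\noindent{\it Proof of Proposition \ref{perfect}.}
We first remove the pockets. Translate the triple to $\{0,t,u\}$, and suppose that $\{0,u\}$ has a pocket $G$. Then $u\in S$, so there is $s\in(0,u)$ with $s,\,u-s\in S$ and $\Om_s\subset G$. As $K_t$ misses $G$, we have $K_t\cap K_s\subset\partial G\subset K\cup K_u$. By Lemma \ref{replace}, the pair $\{t,s\}$ is good and has no pocket. By Lemma \ref{hopf}(ii), applied to $\Om$ and to $-\Om$, the triple $\{0,t,s\}$ is perfect. The total length of the sides that have pockets has dropped by at least $\kappa$. So we eventually reach a perfect triple without pockets.

Since the sets $a_j-K$ have a common point, we may translate this triple so that $a_0,a_1,a_2\in K$. Let $L$ be the lattice generated by the differences $a_i-a_j$, and read indices modulo $3$. For $z\notin K$, let $\alpha_0(z),\alpha_1(z),\alpha_2(z)$ be the values at $a_0,a_1,a_2$ of one continuous branch of $\arg(\cdot-z)$ on $K$. For $z\in K\setminus\{a_0,a_1,a_2\}$, let $\alpha_j(z)$ be any value of $\arg(a_j-z)$. Outside a finite set, define
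\begin{equation}\label{w}
w(z)=\frac1{2\pi}\sum_{i=0}^2\big[\alpha_{i+1}(z-a_{i+2})-\alpha_i(z-a_{i+2})\big].
\end{equation}
Each $\arg(a_i+a_j-z)$ with $i\ne j$ occurs once with each sign, so $w$ takes integer values. It has three further properties.

\smallskip

(a) {\it The function $w$ vanishes outside $\bigcup_jK_{a_j}$.} The three sets have a common point and no pair has a pocket. So for $z$ outside their union, $\arg(\cdot-z)$ has a continuous branch on the union. The $i$-th bracket in \eqref{w} is the increment of this branch from $a_i+a_{i+2}$ to $a_{i+1}+a_{i+2}$. These increments add up to zero.

\smallskip

(b) {\it The integer $k=\sum_jw(y+a_j)$ does not depend on $y\in\Om$.} The three brackets in which the $\alpha$'s are evaluated at $y$ itself cancel. In the other brackets they are evaluated at points $y+a_j-a_{i+2}\notin K$. So the sum extends to a continuous integer-valued function on the connected set $\Om$.

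\smallskip

(c) {\it We have $\sum_{l\in L}w(z+l)=\pm1$ almost everywhere.} Write
$$\alpha_j(z)=\alpha_0(z)+\angle(a_0,a_j;z)+2\pi n_j(z),$$
where the integer $n_j(z)$ vanishes outside $\conv K$. The terms $\alpha_0$ cancel in \eqref{w}. The terms $n_j$ contribute $\sum_j[n_j(z-a_{j+1})-n_j(z-a_{j+2})]$, whose sum over $z+L$ is zero. The angles contribute the winding number about $z$ of the parallelogram with vertices $2a_0,\ a_0+a_2,\ a_1+a_2,\ a_0+a_1$. This parallelogram is a fundamental domain of $L$.

\smallskip

The three sets $\Om_{a_j}$ are disjoint and $|\partial\Om|=0$. So (a), (b) and (c) give
$$k\cdot\#\big(\Om\cap(z-a_0+L)\big)=\pm1$$
for almost every $z$. Both factors are integers, so the second equals $1$. Thus $\Om$ tiles by $L$.\qquad$\Box$

\section{Proof of Theorem \ref{bounded}}

By Proposition \ref{perfect}, it suffices to find a perfect triple for $\Om$ or for $-\Om$. Let
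$$T=(S\setminus\{0\})\cap(K-K)$$
be the compact set of non-zero $t\in S$ for which $K_t$ meets $K$. Fix $p\in K$. As $x\to p$, the condition ``$x\in\Om_u$ and $p\notin K_u$'' eventually fails for each fixed $u$. By dominated convergence,
\begin{equation}\label{mass}
\nu\{u\in T:\ x\in\Om_u,\ p\in K_u\}\longrightarrow1
\end{equation}
as $x\to p$ through points $x\notin K$ with $\nu(x-\Om)=1$. In particular $\nu(T)>0$. Let $T_0$ be the support of $\nu|_T$.

If some point of $T_0$ lies on no special line, let $t_0$ be such a point. Otherwise let $t_0$ be a point of $T_0$ of least modulus. Rotate so that $t_0>0$, and translate $\Om$ so that
$$0\in\Om,\qquad \max_K\re z<t_0/2 .$$
Let $\Om^*$ be a translate of $-\Om$ with the same two properties. A star marks objects formed with $\Om^*$ in place of $\Om$. The sets $\cZ,S,T,T_0$, the measure $\nu$ and the special lines are the same for both domains.

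\subsection{Two points just beyond a neighbor}
Let $\rho$ be the horizontal ray going left from a leftmost point of $K$. The set $K\cup\rho$ is closed, connected and unbounded, and it contains $0$. So $\arg z$ has a continuous branch $\theta$ on its complement, and we take $\theta=0$ far out on the positive axis. For $t$ near $t_0$, the set $K_t$ stays at distance at least $t_0/2$ from $\rho$, and the ray $R_t=[1,\infty)t$ stays away from $K\cup\rho$. In particular, $\theta(t)$ is the principal argument of $t$.

Fix a small $\eta>0$. Let $J$ be a Jordan polygon that surrounds $K$, lies within $\eta$ of $K$ and crosses $\rho$ exactly once. For instance, take the outer boundary of the union of those squares of a fine generic grid, parallel to the axes, that meet $K$. Starting on $\rho$, choose points $z_0,z_1,\dots,z_N=z_0$ in counterclockwise order that cut $J$ into arcs of diameter less than $\eta$. Let $p_i$ be a point of $K$ nearest to $z_i$. Let $C_i$ be the union of the arc from $z_{i-1}$ to $z_i$ with the half-open segments $[z_{i-1},p_{i-1})$ and $[z_i,p_i)$. This set misses $K$ and has diameter at most $3\eta$.

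Let $t\in T_0$ with $|t-t_0|<\eta$. The set $K_t$ meets both $K$ and the exterior of $J$, so it meets $J$. Let $i(t)$ be the last index $i$ for which $K_t$ meets $C_i$. For small $\eta$ we have $i(t)<N$, and $C_{i(t)}$ misses $\rho$. Define $i^*(t)$ in the same way for $\Om^*$. Choose a compact set $X$ of such points $t$, with $\nu(X)>0$, on which both indices are constant. Write $i$ for the first index, and put $p=p_i$. Then
\begin{equation}\label{free}
K+X\ \text{ misses }[z_i,p)\text{ and the arc of $J$ from $z_i$ to $z_N$.}
\end{equation}

Take a point of $[z_i,p)$ very close to $p$, and a tiny disk about it that misses $K$ and $K+X$. By \eqref{mass}, we can choose a point $x$ in this disk and a compact set
$$A\subset\{u\in T_0:\ x\in\Om_u,\ p\in K_u\}\quad\text{with}\quad\nu(A)>1-\tfrac12\nu(X).$$
Choose $p^*,x^*,A^*$ in the same way. Any two points of $A$ overlap, and so do any two points of $A^*$. Neither set meets $X$.

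\subsection{Exchanging two cliques}
For $u\in A$, let $\theta_u$ be the sum of $\theta(x)$ and the increment of $\arg z$ along $K_u$ from $x$ to $u$. Define $\theta^*_v$ for $v\in A^*$ in the same way. Say that $u\in A$ and $v\in A^*$ are {\it linked} if $u-v\in S\setminus\{0\}$. For a linked pair, define $m(u,v)$ by
\begin{equation}\label{m}
\pi\, m(u,v)=[0,p,u](v)-[0,p^*,v]^*(u)+\theta^*_v-\theta_u .
\end{equation}
Reduction modulo $2\pi$ shows that $m(u,v)$ is an odd integer. It changes sign when the roles of $\Om$ and $\Om^*$ are exchanged. Its sign says which of $u$ and $v$ comes first around $0$, and it does so even when they lie on one ray.

\begin{Lem}\label{const}
If $u,u'\in A$ are both linked to $v$, then $m(u,v)=m(u',v)$. The same holds with $A$ and $A^*$ exchanged.
\end{Lem}

\begin{proof}
Since $u$ and $u'$ overlap, Lemma \ref{cross}(i) shows that $0,v\notin[u,u']$. By Lemma \ref{angle},
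$$[0,p,u'](v)-[0,p,u](v)=[u,p,u'](v)=\angle(u,u';v)$$
and $\theta_{u'}-\theta_u=[u,x,u'](0)=\angle(u,u';0)$. A path from $u$ to $u'$ through $\Om^*_u$ and then $\Om^*_{u'}$ misses $K^*\cup K^*_v$. So \eqref{swap} and Lemma \ref{angle} give
$$[0,p^*,v]^*(u')-[0,p^*,v]^*(u)=\angle(u,u';v)-\angle(u,u';0).$$
These three differences cancel in \eqref{m}.
\end{proof}

The next step imitates the meet and join of two maximum antichains in a partially ordered set \cite{D}. Let $A_1$ consist of $A\cap A^*$ and of those $u\in A$ that have a link with $m>0$. Let $A_1^*$ consist of those $v\in A^*$ that have a link with $m<0$. These sets are compact, because $m$ is continuous on the compact set of linked pairs. Put
$$Q=A_1\cup A_1^*,\qquad Q'=(A\setminus A_1)\cup(A^*\setminus A_1^*).$$
Points of $A\cap A^*$ have no links, so both unions are disjoint. Every linked pair has a member in $Q$, so $Q'$ is a clique. By Lemma \ref{const}, no linked pair has both members in $Q$, so $Q$ is a clique too. Condition (B) for $Q'$ gives
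$$\nu(Q)\ge\nu(A)+\nu(A^*)-1>1-\nu(X).$$
By (B) again, $Q\cup X$ is not a clique. For small $\eta$, the set $X$ is a clique. Hence there are $t\in X$ and $u\in Q$ with $u-t\in S\setminus\{0\}$.

\subsection{Passage to the limit}
Now let $\eta\to0$ along a sequence, and mark the above objects by the subscript $\eta$. After passing to a subsequence and, if necessary, exchanging $\Om$ and $\Om^*$, we may assume that $u_\eta\in A_\eta$ and that one of the following holds for all $\eta$:
\begin{itemize}
\item[(I)] $u_\eta\in A^*_\eta$;
\item[(II)] $u_\eta$ is linked to some $v_\eta\in A^*_\eta$, with $m(u_\eta,v_\eta)>0$.
\end{itemize}
We may also assume that all the points involved converge. From now on $t=t_0$ and $u,v,p,p^*$ denote the limits. Then $t,u,u-t\in S\setminus\{0\}$, and
\begin{equation}\label{common}
p\in K\cap K_t\cap K_u,\qquad p^*\in K^*\cap K^*_t .
\end{equation}
In case (II) we also have $v,u-v\in S\setminus\{0\}$ and $p^*\in K^*_v$.

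Let $\gamma_\eta$ be a path from $t_\eta$ to $u_\eta$ in three parts. The first lies in $\Om_{t_\eta}$. The second leads from $\Om_{t_\eta}$ to $x_\eta$, following $C_i$ except for two tiny segments at its ends. It has diameter at most $4\eta$ and misses $K\cup\rho$. The third lies in $\Om_{u_\eta}$. By continuity of increments,
\begin{equation}\label{lift}
\theta_{u_\eta}-\theta(t_\eta)=\gamma_\eta(0)\longrightarrow[t,p,u](0).
\end{equation}
Since $\theta(t_\eta)\to0$, the numbers $\theta_{u_\eta}$ converge. We call their limit $\theta_u$.

\begin{Lem}\label{orient}
We have $\im u>0$ and $\theta_u=\angle(t,u;0)$.
\end{Lem}

\begin{proof}
Suppose first that $u$ is real. By \eqref{common} and Lemma \ref{hopf}(iii), the real axis is special. By the choice of $t_0$, the set $T_0$ then lies on the finitely many special lines, and $t_0$ has least modulus in $T_0$. So $t_\eta$ and $u_\eta$ are real for small $\eta$. There are three possible orders.
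\begin{itemize}
\item If $u_\eta<0$, the second part of $\gamma_\eta$ is a small path from $\Om_{t_\eta}$ to $\Om_{u_\eta}$ that misses $\Om$.
\item If $u_\eta>t_\eta$, then \eqref{free} gives a small path from $p_\eta\in K$ to $x_\eta\in\Om_{u_\eta}$ that misses $\Om_{t_\eta}$.
\item If $0<u_\eta<t_\eta$, then $u_\eta\le t_\eta-\kappa<t_0$.
\end{itemize}
The first two contradict Lemma \ref{hopf}(i), and the third contradicts the minimality of $t_0$. So $u$ is not real. By \eqref{lift} and Lemma \ref{angle}, we get $\theta_u=\angle(t,u;0)<\pi$.

To find the sign of $\im u$, consider the following path $\beta_\eta$. It goes from $u_\eta$ to $x_\eta$ inside $\Om_{u_\eta}$, then to $z_i$ along the segment in \eqref{free}, then along $J$ to $z_N$, and finally along $\rho$ to infinity. It reaches $\rho$ from above, so $\beta_\eta(0)=\pi-\theta_{u_\eta}$.

Both $K$ and the part of $\beta_\eta$ after $x_\eta$ miss $R_{t_\eta}$. On them we can use the branch of $\arg(\cdot-t_\eta)$ with values in $(\theta(t_\eta),\theta(t_\eta)+2\pi)$. This branch equals $\theta(t_\eta)+\pi$ at $0$, and it tends to $\pi$ along $\rho$. Therefore $\beta_\eta(t_\eta)\to-[0,p,u](t)=-\angle(0,u;t)$.

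By \eqref{free}, $\beta_\eta$ misses $K\cup K_{t_\eta}$. So \eqref{swap} applies to $\beta_\eta$ and any chain $\Gamma=[0,r,t_\eta]$. Here $\Gamma(z)\to0$ as $z\to\infty$, and $\Gamma(u_\eta)=\angle(0,t_\eta;u_\eta)$. In the limit we obtain
$$\theta_u=\pi-\angle(0,t;u)+\angle(0,u;t).$$
If $\im u<0$, the right side exceeds $\pi$, which is impossible.
\end{proof}

\subsection{Conclusion of the proof}
If $p^*\in K^*_u$, then $\{0,t,u\}$ is a perfect triple by \eqref{common}. This covers case (I). So assume that we are in case (II) and that $p^*\notin K^*_u$. We show that $\{0,t,v\}$ is then perfect.

Form paths $\gamma^*_\eta$ from $t_\eta$ to $v_\eta$ for $\Om^*$, in the same way as $\gamma_\eta$. As in \eqref{lift}, the numbers $\theta^*_{v_\eta}$ converge to $\theta^*_v=[t,p^*,v]^*(0)$. So \eqref{m} holds for the limit points, with an integer $m\ge1$.

Since $p^*\notin K_u^*$, the path $\gamma^*_\eta$ misses $K^*\cup K^*_{u_\eta}$ for small $\eta$. Choose $r_\eta\in K^*\cap K^*_{u_\eta}$, and assume that $r_\eta\to r$. Apply \eqref{swap} to $[0,r_\eta,u_\eta]^*$ and $\gamma^*_\eta$, and pass to the limit. With Lemma \ref{angle}, this gives
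$$[0,r,u]^*(v)-\angle(0,u;t)=[0,p^*,v]^*(u)-\angle(0,t;u)-\theta^*_v .$$
By Lemma \ref{orient}, the interior angles of the triangle $0,t,u$ are $\theta_u$, $-\angle(0,u;t)$ and $\angle(0,t;u)$. Their sum is $\pi$, so substitution in \eqref{m} yields
$$[0,p,u](v)-[0,r,u]^*(v)=\pi(m+1)\ne0 .$$
By Lemma \ref{angle}, this is possible only if $v\in(0,u)$. Then $[0,p^*,v]^*(u)=0$ and $\theta^*_v=\angle(t,v;0)=\theta_u$. So \eqref{m} becomes
\begin{equation}\label{side}
[0,p,u](v)=\pi m>0 .
\end{equation}

We claim that $K_t\cap K_v\subset K\cup K_u$. Otherwise some tiny disk about a point of $K_t\cap K_v$ misses $K\cup K_u$. Join $t$ to $v$ by a path through $\Om_t$, this disk and $\Om_v$. This path misses $K\cup K_u$, so \eqref{swap} and Lemma \ref{angle} give
$$[0,p,u](v)=\angle(0,u;t)+\angle(t,v;u)-\angle(t,v;0)=-\pi .$$
This contradicts \eqref{side}, and the claim follows.

By Lemma \ref{replace}, the pair $\{t,v\}$ is good. The pairs $\{0,t\}$ and $\{0,v\}$ are good because $t,v\in S$. Lemma \ref{hopf}(ii) gives $p\in K\cap K_t\cap K_v$, and we already know that $p^*\in K^*\cap K^*_t\cap K^*_v$. Hence $\{0,t,v\}$ is a perfect triple. This proves Theorem \ref{bounded}, and with it Theorem \ref{main}.\qquad$\Box$

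\section{Segal's problem, self-affine measures and cylinders}

The theorem of Fuglede and Pedersen \cite{F,P} recalled in the introduction, together with Theorem \ref{main}, gives the following.

\begin{corollary}\label{segal}
Let $\Om\subset\R^2$ be a domain of finite measure. The operators $-i\partial/\partial x$ and $-i\partial/\partial y$ on $C_c^\infty(\Om)$ have strongly commuting self-adjoint extensions in $L^2(\Om)$ if and only if $\Om$ tiles by a lattice.
\end{corollary}

We next return to the questions of \cite{FHL,AL}. In the following result the maps may have different linear parts.

\begin{corollary}\label{affine}
Let $f_j(x)=M_jx+d_j$, $1\le j\le n$, be invertible affine contractions of $\R^2$ with $\sum_j|\det M_j|=1$. Suppose that their attractor $E$ has non-empty connected interior. Then the self-affine measure $\mu$ with weights $|\det M_j|$ is spectral if and only if $E$ tiles by a lattice. If all the $M_j$ are equal, then $\mu$ is spectral and has a lattice spectrum.
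\end{corollary}

\begin{proof}
Since $\sum_j|f_j(E)|=|E|$, the sets $f_j(E)$ intersect in null sets. So $\mu$ is normalized Lebesgue measure on $E$. Choose a composition $f_w$ with $f_w(E)\subset\operatorname{int}E$. Then $\partial E$ is covered by the sets $f_{w'}(\partial E)$, where $w'\ne w$ runs over the words of the same length. Hence $|\partial E|\le(1-|\det M_w|)|\partial E|$, so $|\partial E|=0$. Now apply Theorem \ref{main} to $\operatorname{int}E$. If the $M_j$ are equal, then $E$ is a self-affine tile, and such a set tiles by translations \cite{LW}.
\end{proof}

\begin{corollary}
Fuglede's conjecture holds for every cylinder $\Om\times[0,1]^m$ over a planar domain $\Om$ of finite measure.
\end{corollary}

\begin{proof}
If the cylinder is spectral, then $\Om$ satisfies condition (iv) of Theorem \ref{main}. If the cylinder tiles, then a generic section of the tiling parallel to $\R^2$ shows that $\Om$ satisfies (ii). In both cases $\Om$ tiles by a lattice, and so does the cylinder.
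\end{proof}

\section{Conclusion}

For connected open sets of finite measure in the plane, spectrality, tiling and lattice tiling are the same property. Connectedness cannot be dropped \cite{Z}, and the statement is false for domains in $\R^4$ \cite{GK,Z}.

The proof produces a lattice spectrum, but it does not describe all spectra. The square shows that they need not be lattices. We expect that sliding along one direction is the only freedom, but we have not proved this.

\begin{conjecture}
Every spectrum of a planar domain of finite measure is an affine image of a set $\{(n,k+\alpha_n):n,k\in\Z\}$, where the $\alpha_n$ are real numbers.
\end{conjecture}

\end{document}
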